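# The sharp interface limit of Cahn–Hilliard systems for general well-prepared data: Mullins–Sekerka flow and tumour growth with chemotaxis

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cahn–Hilliard tumour model with chemotaxis and active transport converges to its formally derived free boundary problem for as long as that problem has a smooth solution. We assume only that the initial data and their energy converge. The result holds in every dimension, for smooth and double obstacle potentials, with an algebraic rate. As a special case, it gives quantitative convergence of the Cahn–Hilliard equation to the Mullins–Sekerka flow for all such data. The proof is a relative energy estimate for the diffuse problem.

## 1. Introduction

Let $\Omega\subset\mathbb R^N$, $N\ge2$, be a bounded smooth domain. We consider the system of Garcke, Lam, Sitka and Styles [12], in the form analysed by Garcke and Lam [10]:

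$$
\begin{aligned}
\partial_t\varphi&=\Delta\mu+(\lambda_p\sigma-\lambda_a)h(\varphi),\\
\mu&=\varepsilon^{-1}\Psi'(\varphi)-\varepsilon\Delta\varphi-\chi\sigma,\\
\kappa\,\partial_t\sigma&=\operatorname{div}\big(D(\varphi)\nabla(\sigma-\eta\varphi)\big)-\lambda_c\sigma h(\varphi).
\end{aligned}\tag{1}
$$

Here $\sigma$ is a nutrient, $\chi$ measures chemotaxis and $\eta$ measures active transport. The constant $\gamma$ of [10] has been absorbed into $\varepsilon$ and $\Psi$.

Formal asymptotics [12] predict the following limit as $\varepsilon\to0$. A hypersurface $\Sigma(t)$ separates the tumour $\Omega^+(t)$ from healthy tissue $\Omega^-(t)$, and

$$
\begin{aligned}
&-\Delta\bar\mu=(\lambda_p\bar\sigma-\lambda_a)h(\pm1),\qquad
\kappa\partial_t\bar\sigma=D(\pm1)\Delta\bar\sigma-\lambda_c\bar\sigma h(\pm1)&&\text{in }\Omega^\pm,\\
&[\bar\mu]=0,\qquad[\bar\sigma]=2\eta,\qquad 2\bar\mu+\chi(\bar\sigma^++\bar\sigma^-)=c_0H&&\text{on }\Sigma,\\
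&2V=-[\partial_\nu\bar\mu],\qquad 2\kappa\eta V=-[D\partial_\nu\bar\sigma]&&\text{on }\Sigma.
\end{aligned}\tag{2}
$$

The normal $\nu$ points out of $\Omega^+$, $V$ is the normal velocity, $H=\operatorname{div}\nu$, $[f]=f^+-f^-$, and $c_0=\int_{-1}^1\sqrt{2\Psi}$. Without nutrient and sources, (1) is the Cahn–Hilliard equation and (2) is the Mullins–Sekerka flow, as derived by Pego [17].

### Previous results

For the Cahn–Hilliard equation, the best results known to us are the following.

- Alikakos, Bates and Chen [2] proved convergence to smooth solutions, for smooth potentials and for data built from a high-order matched asymptotic expansion.
- For general data, Chen [3] proved subsequential convergence to varifold solutions. Stoth [22] treated radial solutions. Le [15] identified the limit flow under regularity assumptions on the limiting interface itself.
- Fischer, Hensel, Laux and Simon [8] proved weak–strong uniqueness and stability for the varifold solutions of Hensel and Stinson [13] when $N=2,3$. Their theorem concerns the sharp interface problem, and its proof reduces to $C^1$ graphs.

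For tumour models, Rocca and Scala [19] and Fei, Tao and Wang [6] treated a modified system with a gradient flow structure. Riva and Rocca [18] obtained subsequential varifold limits of (1) for $N\le3$ and $\chi=\eta=0$, under a condition that forces $h(1)=0$. They leave chemotaxis as an open problem. They also note that the relative entropy method, known for the Allen–Cahn equation [9], is not available for Cahn–Hilliard equations.

### What is new

Theorem 1 supplies that method. It justifies (2) with chemotaxis, active transport, phase-dependent diffusivity and proliferation inside the tumour. To our knowledge it is also new for the Cahn–Hilliard equation itself, in three respects:

1. It identifies the limit for all data with converging energy, in every dimension.
2. It gives a rate for such data, which is new also for $N=2,3$.
3. It includes the double obstacle potential.

As in [2], the existence of a smooth limit solution whose interface stays away from $\partial\Omega$ is a hypothesis. We do not expect our exponent to be optimal.

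### The main idea

The gradient of $\bar\mu$ jumps across $\Sigma$. After correcting for this jump, the relative energy inequality has one critical term, which pairs the flux error with the region between the two interfaces.

We approximate the indicator of that region, times $\nu$, by gradients of nonnegative functions $w$, each essentially supported in one phase of $\varphi(t)$. Since $|\varphi|$ is essentially at most $1$, the function $t'\mapsto\int\varphi(t')w$ is almost extremal at $t'=t$. Its forward and backward difference quotients then bound the critical term from both sides. The diffuse interface need not be a graph, because its irregular part can be cut out at the cost of a small fraction of the dissipation.

## 2. Statement

The constants $\chi,\eta,\kappa,\lambda_p,\lambda_a,\lambda_c$ are nonnegative. The functions $h\ge0$ and $D\ge D_0>0$ are bounded and Lipschitz. The potential is of one of two types.

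- **(P1)** $\Psi\in C^\infty(\mathbb R)$ is nonnegative and vanishes exactly at $\pm1$, with $\Psi''(\pm1)>0$ and $\liminf_{|s|\to\infty}\Psi''(s)>0$.
- **(P2)** $\Psi$ is a positive multiple of $1-s^2$ on $[-1,1]$ and is $+\infty$ elsewhere. Then $\Psi'(\varphi)$ denotes a selection of the subdifferential.

We impose one of two boundary conditions.

- **(D)** $\varphi=-1$, $\mu=\mu_\infty$, $\sigma=\sigma_\infty$ on $\partial\Omega$. We set $\mathcal H=H^1_0(\Omega)$. The case $\kappa=0$ is allowed.
- **(N)** Homogeneous Neumann conditions, with $\kappa>0$. We set $\mathcal H=H^1(\Omega)$.

We give $\mathcal H$ the full $H^1$ inner product. The dual norm is $\|\cdot\|_*$, and $\mathcal N=(1-\Delta)^{-1}:\mathcal H'\to\mathcal H$ is the Riesz map. Unlabelled integrals and the norms $\|\cdot\|_p$ are over $\Omega$.

A *weak solution* of (1) has

$$\varphi\in L^2(0,T;H^2),\qquad \mu,\sigma\in L^2(0,T;H^1),\qquad \partial_t\varphi,\ \kappa\partial_t\sigma\in L^2(0,T;\mathcal H'),$$

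and its energy

$$E_\varepsilon(\varphi)=\int e,\qquad e=\tfrac\varepsilon2|\nabla\varphi|^2+\varepsilon^{-1}\Psi(\varphi),$$

is bounded in time. The first and third equations are tested against $\mathcal H$, and the second holds a.e. For existence in the three-dimensional tumour model see [10, 11].

A *smooth solution* of (2) on $[0,T]$ consists of smoothly evolving nonempty smooth open sets $\Omega^+(t)\Subset\Omega$ and functions $\bar\mu,\bar\sigma$. These functions are smooth on the closure of each space-time phase and satisfy the boundary conditions of $\mu,\sigma$. For Mullins–Sekerka flow such solutions exist locally in time [4, 5]. Concentric spheres in a ball, with $\kappa=0$ and constant Dirichlet data, give examples for the tumour system: (2) then reduces to an ODE for the radius.

### The relative energy

Let $d$ be the signed distance to $\Sigma(t)$, negative in $\Omega^+$. Fix $r_0\le1$ so that $\{|d|\le4r_0\}\subset\Omega$ is a regular tubular neighbourhood for all $t$. There we write $x=p+s\nu(p)$, and we extend functions on $\Sigma$ constantly along normals. Choose $\zeta\in C_c^\infty(-r_0,r_0)$ with $0\le\zeta\le1$ and $\zeta(s)=1$ exactly when $s=0$. Put $\xi=\zeta(d)\nu$. Define

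$$
u=\frac1{c_0}\int_{-1}^{\max(-1,\min(\varphi,1))}\sqrt{2\Psi},\qquad \bar u=1_{\Omega^+},\qquad\bar\varphi=2\bar u-1,
$$

$$
v=u-\bar u,\qquad g=\varphi-\bar\varphi,\qquad n=\sigma-\eta\varphi,\qquad m=\mu+\chi n .
$$

The corresponding functions $\bar n,\bar m$ are continuous across $\Sigma$, and $2\bar m=c_0H$ there. Following [9, 8], set

$$
e_{\rm rel}=e+c_0\,\xi\cdot\nabla u\ge0,\qquad X=\int e_{\rm rel},\qquad W=\int|v||d|.
$$

Our error functional is

$$
\mathcal E=X+W+\|g\|_*^2+\kappa\|n-\bar n\|_2^2+\varepsilon^{1/2}.
$$

Integration by parts gives

$$
X=E_\varepsilon(\varphi)-c_0|\Sigma|-c_0\int v\operatorname{div}\xi. \tag{3}
$$

**Theorem 1.** *Suppose (2) has a smooth solution on $[0,T]$. There are $\delta_0,C>0$, independent of $\varepsilon$, such that every weak solution of (1) on $[0,T]$ with $\mathcal E(0)\le\delta_0$ satisfies*

$$
\sup_{[0,T]}\mathcal E\le C\big(\mathcal E(0)+\varepsilon^{1/40}\big).
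$$

*Moreover,*

$$
\begin{aligned}
&\sup_{[0,T]}\Big(\|\varphi-\bar\varphi\|_2^2+\kappa\|\sigma-\bar\sigma\|_2^2+\big|E_\varepsilon(\varphi)-c_0|\Sigma|\big|\Big)\\
&\qquad+\int_0^T\Big(\|\mu-\bar\mu\|_{H^1}^2+\|n-\bar n\|_{H^1}^2\Big)dt\le C\big(\mathcal E(0)+\varepsilon^{1/40}\big)^{1/2}.
\end{aligned}\tag{4}
$$

**Corollary 2.** *Suppose that, as $\varepsilon\to0$, $\varphi_\varepsilon(0)\to\bar\varphi(0)$ and $\kappa\sigma_\varepsilon(0)\to\kappa\bar\sigma(0)$ in $L^2$, and $E_\varepsilon(\varphi_\varepsilon(0))\to c_0|\Sigma(0)|$. Then the left side of (4) tends to zero.*

Indeed, $|v|\le C|g|$, so (3) gives $\mathcal E(0)\to0$.

Below, constants depend only on $\Omega$, $T$, the coefficients and the smooth solution, unless stated otherwise. Geometric constants are uniform in $t$ by compactness.

## 3. A quantitative discrepancy estimate

Let $\Xi=\frac\varepsilon2|\nabla\varphi|^2-\varepsilon^{-1}\Psi(\varphi)$. Smallness of $\Xi_+$ goes back to Chen [3]; see also [20]. We prove the version we need by integrating Modica's differential inequality [16].

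**Lemma 3.** *Let $U\Subset\Omega$ and $\varepsilon\le1$. Let $\varphi\in H^2$ satisfy its boundary condition, and let $f=\varepsilon^{-1}\Psi'(\varphi)-\varepsilon\Delta\varphi\in H^1$. If*

$$E_\varepsilon(\varphi)+\|f\|_2^2+\varepsilon\|\nabla f\|_2^2\le M,$$

*then $\int_U\Xi_+\le C(M,U)\,\varepsilon^{1/8}$.*

*Proof. Step 0: regularisation.* Choose $L$ so that $\Psi(s)+Ls^2/2$ is uniformly convex. Take smooth $f_j\to f+L\varphi/\varepsilon$ in $H^1$, and let $\varphi_j$ minimise

$$E_\varepsilon(w)+\int\Big(\frac{L}{2\varepsilon}w^2-f_jw\Big)\quad\text{over }w\in-1+\mathcal H.$$

By uniform convexity, $\varphi_j\to\varphi$ in $H^1$ and $E_\varepsilon(\varphi_j)\to E_\varepsilon(\varphi)$. Also $f_j-L\varphi_j/\varepsilon\to f$ in $H^1$. By Fatou's lemma it suffices to treat $\varphi_j$.

Set $O=\Omega$ in case (P1) and $O=\{|\varphi|<1\}$ in case (P2). By the maximum principle and regularity for elliptic and obstacle problems, we may thus assume that $\varphi\in C^1(\overline\Omega)\cap H^2$ and that $\varphi,f$ are smooth in $O$. On $\Omega\setminus O$ we have $\nabla\varphi=0$.

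Write $\nabla_\varepsilon=\varepsilon\nabla$, and define $\operatorname{div}_\varepsilon$ and $\Delta_\varepsilon$ accordingly. Put

$$F=\varepsilon f,\qquad q=|\nabla_\varepsilon\varphi|^2,\qquad P=\tfrac12q-\Psi(\varphi)=\varepsilon\Xi.$$

Then $\Delta_\varepsilon\varphi=\Psi'(\varphi)-F$ in $O$, and

$$\int(q+\Psi)\le C\varepsilon,\qquad\|F\|_2\le C\varepsilon,\qquad\|\nabla_\varepsilon F\|_2\le C\varepsilon^{3/2}.$$

*Step 1: preliminary bounds.* For some fixed $R\ge2$ and all $\ell\in(0,1]$,

$$
\int_O\Psi'(\varphi)^2\le C\varepsilon,\qquad\int_{\{|\varphi|\ge R\}}q\le C\varepsilon^{3/2},\qquad\int_{\{P>0,\ q<\ell^2\}}q\le C\ell\varepsilon. \tag{5}
$$

In case (P1), every locally Lipschitz $\Phi$ with $\Phi(-1)=0$ satisfies

$$\int\big(\Phi'(\varphi)q+\Phi(\varphi)\Psi'(\varphi)\big)=\int F\Phi(\varphi).$$

The choice $\Phi=\Psi'$ gives the first bound, since $\Psi''\ge-L$. The choice $\Phi(s)=\operatorname{sgn}(s)(|s|-R)_+$ gives the second, since $\Phi\Psi'\ge0$ and $\Phi^2\le C\Psi$ for large $R$.

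For the third bound we may assume $\ell$ is small. On the set in question $\Psi<\ell^2$, so $\varphi$ is within $C\ell$ of a well $\pm1$. Let $\Phi$ be $s\mp1$ truncated at height $C\ell$, multiplied by a fixed cutoff near that well. Then $\Phi\Psi'\ge0$, $|\Phi|\le C\ell$ and $\Phi'\ge1_{\{|s\mp1|<C\ell\}}-C'\ell$. This gives the bound.

In case (P2), $\Delta_\varepsilon\varphi=(-c\varphi-F)1_O$ a.e., with $c>0$. Multiply by $\Delta_\varepsilon\varphi$ and integrate by parts. On $\partial\Omega$, the product of $\varphi$ and its outer normal derivative is nonnegative. Hence $\|\Delta_\varepsilon\varphi\|_2^2\le C\varepsilon$, which gives the first bound. It follows that $|O|\le C\int_O(\Psi+\Psi'^2)\le C\varepsilon$, which gives the third. The second is trivial.

*Step 2: the gradient of $P$.* On $\{P>0\}\subset O$, with $A=\nabla_\varepsilon^2\varphi$,

$$
\nabla_\varepsilon P=A\nabla_\varepsilon\varphi-\Psi'\nabla_\varepsilon\varphi,\qquad
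\Delta_\varepsilon P=|A|^2-\Psi'^2+\Psi'F-\nabla_\varepsilon F\cdot\nabla_\varepsilon\varphi.
$$

Use $q|A|^2\ge|\nabla_\varepsilon P+\Psi'\nabla_\varepsilon\varphi|^2$ and $\nabla_\varepsilon q=2\nabla_\varepsilon P+2\Psi'\nabla_\varepsilon\varphi$. This gives

$$
\operatorname{div}_\varepsilon\frac{\nabla_\varepsilon P}{q}\ge-\frac{|\nabla_\varepsilon P|^2}{q^2}+\frac{\Psi'F-\nabla_\varepsilon F\cdot\nabla_\varepsilon\varphi}{q}.
$$

Let $\omega\in C_c^\infty(\Omega;[0,1])$ equal $1$ on $U$. For $\alpha>0$ let $P_\alpha=(P-\alpha)_+\le q/2$. Test the inequality with $\omega^2P_\alpha$. For $Q=\int\omega^2|\nabla_\varepsilon P_\alpha|^2/q$ we obtain

$$
\tfrac12Q\le\int\omega|\nabla_\varepsilon\omega||\nabla_\varepsilon P_\alpha|+\tfrac12\int_O\big(|\Psi'F|+|\nabla_\varepsilon F|\sqrt q\big)\le C\varepsilon^{3/2}(Q^{1/2}+1).
$$

Thus $Q\le C\varepsilon^{3/2}$, and Cauchy–Schwarz gives $\int\omega|\nabla_\varepsilon P_\alpha|\le C\varepsilon^{5/4}$.

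*Step 3: conclusion.* On $\{P>0\}$, the unit field $\mathbf t=\nabla_\varepsilon\varphi/\sqrt q$ satisfies

$$\operatorname{div}_\varepsilon\mathbf t=-F/\sqrt q-\mathbf t\cdot\nabla_\varepsilon P/q.$$

Let $\varphi_R$ be $\varphi$ truncated at $\pm R$. Since $\int\operatorname{div}_\varepsilon(\omega\varphi_RP_\alpha\mathbf t)=0$,

$$
\int_{\{|\varphi|<R\}}\omega P_\alpha\sqrt q\le C\int\big(\omega|\nabla_\varepsilon P_\alpha|+|F|\sqrt q+\varepsilon q\big)\le C\varepsilon^{5/4}.
$$

Let $\alpha\to0$ and use (5). Then $\int\omega P_+\le C(\varepsilon^{5/4}/\ell+\ell\varepsilon+\varepsilon^{3/2})$. Take $\ell=\varepsilon^{1/8}$. ∎

## 4. Geometry at a fixed time

From now on we work at times when $\mathcal E$ is sufficiently small. Statements that use the equations are meant for a.e. such time.

For both potentials, $|\varphi-(2u-1)|^2+u(1-u)\le C\Psi(\varphi)$. By (3) the energy is bounded. Therefore

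$$
\|g-2v\|_2^2+\int u(1-u)\le C\varepsilon,\qquad\|\varphi^2-1\|_1\le C\varepsilon^{1/2},\qquad\|v\|_1+\|g\|_2^2\le C\mathcal E^{1/2}. \tag{6}
$$

The last bound uses $\|v\|_1\le Cr+W/r$ for $r>0$.

Let $\mathbf n=-\nabla\varphi/|\nabla\varphi|$, taken to be any unit vector where $\nabla\varphi=0$. Put $\mathsf a=\sqrt\varepsilon|\nabla\varphi|$ and $\mathsf b=\sqrt{2\Psi/\varepsilon}\,1_{\{|\varphi|<1\}}$. Then

$$c_0\nabla u=-\mathsf{ab}\,\mathbf n,\qquad 2e_{\rm rel}\ge(\mathsf a-\mathsf b)^2+\mathsf{ab}\,|\mathbf n-\xi|^2.$$

Since $\mathsf a^2\le(\mathsf a-\mathsf b)^2+2\mathsf{ab}$, we get as in [9]

$$
(\mathsf a^2+\mathsf{ab})|\mathbf n-\xi|^2+|\mathsf a^2-\mathsf{ab}|\,|\mathbf n-\xi|\le Ce_{\rm rel}. \tag{7}
$$

Let $\theta$ be a smooth cutoff function of $d$, equal to $1$ for $|d|\le r_0$ and supported in $\{|d|<2r_0\}$. For a smooth function $a$ on the evolving interface, put

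$$Y_a=\theta a\nu,\qquad B=Y_V.$$

### 4.1 Lipschitz approximation

We use truncation by a maximal function, as in [1]. Let $I=(-3r_0,3r_0)$ and

$$\Lambda(p)=\int_Ie_{\rm rel}(p,s)\,ds,\qquad k_0(p)=\int_Iv(p,s)\,ds.$$

We work on each component of $\Sigma$, with geodesic balls $\Sigma_r(p)$. We write $\operatorname{avg}$ for a mean value.

Let $\delta>0$ be a small constant, to be fixed in Lemma 8. Constants written $\hat C$ do not depend on $\delta$. Let $G$ be the set of common Lebesgue points $p$ of $\Lambda$ and $k_0$ such that $\operatorname{avg}_{\Sigma_r(p)}\Lambda\le\delta^2$ for all $r>0$. Let $\rho=\operatorname{dist}(\cdot,G)$.

**Lemma 4.** *There is a function $j\ge0$ with $\int j\le C\varepsilon$ such that, a.e. in $\Sigma\times I$,*

$$
|u-1_{\{s<k_0(p)\}}|\le1_{\{\Lambda\ge c_0/4\}}(p)+j. \tag{8}
$$

*For $p\in G$ and $r>0$,*

$$
\operatorname{avg}_{\Sigma_r(p)}|k_0-k_0(p)|\le\hat C\delta r. \tag{9}
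$$

*There is a $1$-Lipschitz function $k$ on $\Sigma$, equal to $k_0$ on $G$, with the following properties. Put $v_k=1_{\{d<k\}}-\bar u$ in $\{|d|<3r_0\}$ and $v_k=0$ elsewhere. Then*

$$
\|k\|_{H^1(\Sigma)}^2+\|\rho\|_{H^1(\Sigma)}^2+\|\rho\|_{L^1(\Sigma)}\le C(X+W),\qquad\|v-v_k\|_1\le C(X+W+\varepsilon). \tag{10}
$$

*In particular $\|g-2v_k\|_2^2\le C\mathcal E$, and $\|k\|_\infty+\|\rho\|_\infty\to0$ uniformly as $\mathcal E\to0$.*

*Proof.* Where $\partial_su>0$ we have $c_0\partial_su\le e\le e_{\rm rel}$. So on a fibre with $\Lambda<c_0/4$, the total increase of $u$ is less than $1/4$.

On such a fibre let $s_0=\inf\{s\in I:u<1/2\}$, with $s_0=3r_0$ if the set is empty. Then $u\ge1/2$ before $s_0$ and $u\le3/4$ after it. Hence $|u-1_{\{s<s_0\}}|\le4u(1-u)$. Integrating gives $|k_0-s_0|\le4\int_Iu(1-u)$, and so

$$\int_I|u-1_{\{s<k_0\}}|\le8\int_Iu(1-u).$$

With (6) this proves (8).

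Next, $\int_Ie\,ds=\Lambda+c_0\int_I\zeta'u\,ds\le\Lambda+\hat C$. The tangential part of $\nabla u$ is at most $|\nabla u||\mathbf n-\xi|$. By (7) and Cauchy–Schwarz,

$$|\nabla_\Sigma k_0|\le\hat C(\Lambda^{1/2}+\Lambda).$$

Poincaré's inequality on dyadic balls now gives (9). Consequently $k_0|_G$ is $\hat C\delta$-Lipschitz. For small $\delta$ it extends to a $1$-Lipschitz function $k$ with $|k|\le3r_0$.

The maximal inequality gives $|\Sigma\setminus G|\le\hat C\delta^{-2}X$. On $G$ we have $\Lambda\le\delta^2<c_0/4$ and, a.e., $|\nabla_\Sigma k|^2=|\nabla_\Sigma k_0|^2\le C\Lambda$. Also $k_0^2\le4\int_I|v||s|\,ds$, because $|v|\le1$. The function $\rho$ is $1$-Lipschitz and vanishes on $G$. These facts and (8) give (10). Finally, $1$-Lipschitz functions with small $L^2$ norm are uniformly small. ∎

We may therefore assume $|k|<r_0$.

### 4.2 Correctors

For smooth $a$, define $\psi_a\in\mathcal H$ by

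$$
(\psi_a,w)_{H^1}=\int g\,Y_a\cdot\nabla w\qquad\text{for all }w\in\mathcal H. \tag{11}
$$

These functions compensate for the jumps of $\nabla\bar\mu$ and $\nabla\bar n$. A different compensating field serves a similar purpose in [7].

Clearly $\|\psi_a\|_{H^1}\le C\|g\|_2$. Taking $\mathcal Nw$ as test function and using interior elliptic regularity,

$$
\int\psi_aw=\int g\,Y_a\cdot\nabla\mathcal Nw,\qquad\|\psi_a\|_2\le C\|g\|_*. \tag{12}
$$

**Lemma 5.** *Let $w\in H^1(\Omega)$.*

*(a) $\int|g||w|\le C\mathcal E^{1/2}\|w\|_{H^1}$.*

*(b) If $Z$ is a smooth tangential field on $\Sigma$, then $|\int v_kZ\cdot\nabla w|\le C_Z\mathcal E^{1/2}\|w\|_{H^1}$.*

*(c) $\|\nabla\psi_a-gY_a\|_2^2\le C\mathcal E$. Moreover $|\psi_a|\le\psi^*$ for some $\psi^*$ with $\|\psi^*\|_{H^1}^2\le C\mathcal E$.*

*(d) Let $\beta>0$. If $\mathcal E$ is small in terms of $\beta$, then $W\le\beta X+C_\beta(\|g\|_*^2+\varepsilon)$.*

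*Proof.* (a) We may replace $g$ by $2v_k$. The one-dimensional Sobolev inequality gives

$$\int|v_k||w|\le C\int_\Sigma|k|\sup_{s\in I}|w|\le C\|k\|_{L^2(\Sigma)}\|w\|_{H^1}.$$

(b) Integrate by parts between $\Sigma$ and the graph of $k$. The normal component of $Z$ vanishes on $\Sigma$ and is $O(|\nabla_\Sigma k|)$ on the graph. The integral is thus at most $C\int_\Sigma(|k|+|\nabla_\Sigma k|)\sup_s|w|$, and we conclude as in (a).

(c) Let $\hat\psi=2\theta a\,(\min(d,k)-\min(d,0))$. Then

$$|\hat\psi|\le C\theta|k|,\qquad\nabla\hat\psi=2v_kY_a+O(|k|+|\nabla_\Sigma k|)$$

in the tube. So (10) and (11) give $\|\psi_a-\hat\psi\|_{H^1}^2\le C\mathcal E$. Take $\psi^*=|\psi_a-\hat\psi|+C\theta|k|$.

(d) Let $0<r<r_0$ and $N'=N/(N-1)\in(1,2]$. On $\{|d|>r\}$ we have $|\nabla v|\le C_re_{\rm rel}$. Since $|v|=v^2+u(1-u)\le|v|^{N'}+u(1-u)$, Sobolev's inequality gives

$$\int_{\{|d|>r\}}|v|\le C_r(X+W)^{N'}+C\varepsilon.$$

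On the remaining set,

$$\int_{\{|d|\le r\}}|v||d|\le r\|v-v_k\|_1+C\|k\|_{L^2(\Sigma)}^2.$$

Ehrling's lemma gives $\|k\|_{L^2}^2\le r\|k\|_{H^1}^2+C_r\|k\|_{(C^1)'}^2$ on $\Sigma$. Write $dx=J\,dp\,ds$. For $f\in C^1(\Sigma)$ we have $\int_\Sigma kf=\int v_k\theta f/J$. Hence

$$\|k\|_{(C^1)'}\le C(\|g\|_*+\|g-2v_k\|_1)\le C(\|g\|_*+X+W+\varepsilon^{1/2}).$$

Altogether,

$$W\le Cr(X+W)+C_r\big((X+W)^{N'}+\|g\|_*^2+\varepsilon\big).$$

Choose first $r$ and then $\mathcal E$ small. ∎

### 4.3 The stress identity

The tensor $\mathbb T=e\,\mathrm{Id}-\varepsilon\nabla\varphi\otimes\nabla\varphi$ has divergence $(m+\chi\eta\varphi)\nabla\varphi$. This also holds for (P2), since $\nabla\varphi=0$ a.e. on the contact set. So for $Y\in C_c^1(\Omega;\mathbb R^N)$,

$$
\int\mathbb T:\nabla Y=\int\varphi\operatorname{div}(mY)+\frac{\chi\eta}2\int(\varphi^2-1)\operatorname{div}Y. \tag{13}
$$

Take $Y=Y_a$. Then $(\nabla Y)\xi=(\xi\cdot\nabla)Y=0$, and (7) gives

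$$
\mathsf a^2\,\mathbf n\cdot(\nabla Y)\mathbf n=\mathsf a^2\,\xi\cdot(\nabla Y)(\mathbf n-\xi)+O(e_{\rm rel})=-c_0\,\xi\cdot(\nabla Y)\nabla u+O(e_{\rm rel}).
$$

Thus

$$\mathbb T:\nabla Y_a=-c_0Y_a^\sharp\cdot\nabla u+O(e_{\rm rel}),\qquad Y_a^\sharp:=\xi\operatorname{div}Y_a-(\nabla Y_a)^{\mathsf T}\xi.$$

On $\Sigma$ we have $c_0Y_a^\sharp\cdot\nu=c_0Ha=2\bar ma$. Integrating by parts and using (6), we obtain

$$
\int\varphi\operatorname{div}\big((m-\bar m)Y_a\big)=\int v\operatorname{div}\big(c_0Y_a^\sharp-2\bar mY_a\big)+O(\mathcal E). \tag{14}
$$

## 5. The corrected equations

Let $b=-\frac12[\partial_\nu\bar\sigma]$, so that $[\nabla\bar n]=-2b\nu$. Put $a_*=V+\chi b$ and define

$$
\tilde\mu=\mu-\bar\mu+\psi_V,\qquad\tilde n=n-\bar n+\psi_b,\qquad\tilde m=\tilde\mu+\chi\tilde n=m-\bar m+\psi_{a_*}.
$$

These functions lie in $\mathcal H$. The relative dissipation is

$$\mathcal D=\|\nabla\tilde\mu\|_2^2+\|\nabla\tilde n\|_2^2.$$

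**Lemma 6.** *There is a function $S$ with $\int|S||w|\le C\mathcal E^{1/2}\|w\|_{H^1}$ for all $w\in H^1$ such that, for $w\in\mathcal H$,*

$$
\langle\partial_t\varphi,w\rangle=-\int\nabla\tilde\mu\cdot\nabla w+\int\varphi\operatorname{div}(Bw)+\int Sw. \tag{15}
$$

*The same identity holds with $g$ in place of $\varphi$ on both sides. Moreover,*

$$
\kappa\langle\partial_t(n-\bar n),w\rangle=-\int\big(D(\varphi)\nabla\tilde n-\kappa\eta\nabla\tilde\mu\big)\cdot\nabla w+O(\mathcal E^{1/2}\|w\|_{H^1}), \tag{16}
$$

$$
\|\tilde n\|_2^2\le C\mathcal E,\qquad\|\tilde\mu\|_2^2\le C(\mathcal D+\mathcal E). \tag{17}
$$

*Proof.* By the jump conditions in (2), the smooth solution satisfies the first and third equations of (1) weakly. Also

$$\langle\partial_t\bar\varphi,w\rangle=2\int_\Sigma Vw=\int\bar\varphi\operatorname{div}(Bw).$$

Subtract the two versions of the first equation and use (11). This gives both forms of (15), with

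$$
S=(\lambda_p\sigma-\lambda_a)h(\varphi)-(\lambda_p\bar\sigma-\lambda_a)h(\bar\varphi)-\psi_V-g\operatorname{div}B.
$$

Since $|S|\le C(|g|+|\tilde n|+|\psi_V|+|\psi_b|)$, the bound on $S$ will follow from Lemma 5 and the first bound in (17).

The difference of the nutrient fluxes is $D(\varphi)\nabla\tilde n+\mathcal J$, where

$$\mathcal J=-D(\varphi)\nabla\psi_b+\big(D(\varphi)-D(\bar\varphi)\big)\nabla\bar n.$$

Replace $\nabla\psi_b$ by $2v_kb\nu=-v_k[\nabla\bar n]$, and then $\varphi$ by $\bar\varphi+2v_k$. The result is supported in $\{v_k\ne0\}$, where we replace $\nabla\bar n$ by its one-sided trace on $\Sigma$. Each replacement costs $O(\mathcal E^{1/2})$ in $L^2$. Checking the cases $v_k=\pm1$, we are left with

$$v_k[D\nabla\bar n]=v_k(-2\kappa\eta B+Z),$$

where $Z$ is tangential. Lemma 5(a), (b) now yields

$$
\kappa\langle\partial_t(\sigma-\bar\sigma),w\rangle=-\int\big(D(\varphi)\nabla\tilde n-\kappa\eta gB\big)\cdot\nabla w-\lambda_c\int h(\varphi)\tilde nw+O(\mathcal E^{1/2}\|w\|_{H^1}).
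$$

If $\kappa=0$, we are in case (D), and the choice $w=\tilde n$ gives $\|\tilde n\|_{H^1}^2\le C\mathcal E$. If $\kappa>0$, then $\|\tilde n\|_2^2\le C\mathcal E$ by (12). Subtracting $\kappa\eta$ times the equation for $g$ gives (16).

In case (D), the bound on $\tilde\mu$ is Poincaré's inequality. In case (N) we must bound the mean of $\tilde m$. For $a=1$, the right side of (14) is $O(\mathcal E^{1/2})$. By Lemma 5(c) and (6),

$$
\Big|\int\varphi\operatorname{div}(\psi_{a_*}Y_1)\Big|\le2\int_\Sigma|\psi_{a_*}|+C\|g\|_2\|\psi_{a_*}\|_{H^1}\le C\mathcal E^{1/2}.
$$

Hence $\int\varphi\operatorname{div}(\tilde mY_1)=O(\mathcal E^{1/2})$. Since $\int\varphi\operatorname{div}Y_1\ge|\Sigma|$ for small $\mathcal E$, Poincaré's inequality gives $|\operatorname{avg}_\Omega\tilde m|\le C(\mathcal E^{1/2}+\|\nabla\tilde m\|_2)$. ∎

## 6. The relative energy inequality

**Proposition 7.** *The function $\mathcal E$ is continuous on $[0,T]$. There are $c,C>0$ and an absolutely continuous function $\mathcal L$ such that, when $\mathcal E$ is small, $c\mathcal E\le\mathcal L\le C\mathcal E$ and*

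$$
\mathcal L'+c\,\mathcal D\le C\mathcal E+2\int v\,Y_{a_*}\cdot\nabla\tilde\mu. \tag{18}
$$

*Proof.* Write $\mathcal R=\mathcal E^{1/2}(\mathcal D+\mathcal E)^{1/2}$.

*Step 1: a chain rule.* Let

$$\mathcal F=E_\varepsilon(\varphi)-\frac{\chi\eta}2\int(\varphi^2-1)-\int\bar m\varphi.$$

By semiconvexity of $\Psi$, for a.e. $t$ and every $t'$,

$$
\begin{aligned}
\mathcal F(t')-\mathcal F(t)\ge{}&\int(m-\bar m)(t)\,\big(\varphi(t')-\varphi(t)\big)-\int\big(\bar m(t')-\bar m(t)\big)\varphi(t')\\
&-C_\varepsilon\|\varphi(t')-\varphi(t)\|_2^2.
\end{aligned}
$$

Take $t'=t\pm\tau$, divide by $\tau$ and let $\tau\to0$. The last term tends to zero in $L^1(dt)$, because $\|\cdot\|_2^2\le\|\cdot\|_*\|\cdot\|_{H^1}$ on $\mathcal H$. Thus, in distributions,

$$\mathcal F'=\langle\partial_t\varphi,m-\bar m\rangle-\int\varphi\,\partial_t\bar m.$$

By lower semicontinuity, $\mathcal F$ is everywhere at most its absolutely continuous representative. Averaging the semiconvexity inequality over $t$ in a shrinking interval with endpoint $t'$ gives the reverse bound. So $\mathcal F$ is absolutely continuous on $[0,T]$. Since $\varphi$ and $\kappa(n-\bar n)$ are continuous in $L^2$, (3) shows that $\mathcal E$ is continuous. This step needs no smallness.

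*Step 2: the interfacial part.* Put $\mathcal B=\mathcal F+\int\bar m\bar\varphi-c_0|\Sigma|$ and $z=c_0\operatorname{div}\xi-2\bar m$. The function $z$ is smooth on each side of $\Sigma$ and vanishes on $\Sigma$. The derivative $\partial_t+B\cdot\nabla$ is tangent to the space-time interface. Therefore

$$|z|+|\partial_tz+\operatorname{div}(zB)|\le C|d|.$$

By (3) and (6),

$$
\mathcal B=X+\int vz+O(\varepsilon^{1/2})=X+O(W+\varepsilon^{1/2}). \tag{19}
$$

Since $c_0\frac d{dt}|\Sigma|=2\int_\Sigma\bar mV$, Step 1 and (15) give

$$
\mathcal B'=-\int\nabla\tilde\mu\cdot\nabla(m-\bar m)+\int S(m-\bar m)+\Big\{\int\varphi\operatorname{div}\big((m-\bar m)B\big)-\int g\,\partial_t\bar m\Big\}.
$$

For $|d|\le r_0$ we have $\partial_td+B\cdot\nabla d=0$. As $\xi$ is the gradient of a function of $d$, this gives $\partial_t\xi+\nabla(B\cdot\xi)=0$. In components,

$$B^\sharp_i=\partial_t\xi_i+\sum_j\partial_j(B_j\xi_i).$$

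Using $(\xi\cdot\nabla)B=0$, we get $\operatorname{div}B^\sharp=\partial_t\operatorname{div}\xi+\operatorname{div}(B\operatorname{div}\xi)$. By (14), the expression in braces is

$$\int v\,\big(\partial_tz+\operatorname{div}(zB)\big)+O(\mathcal E)=O(\mathcal E).$$

In the other two terms write $m-\bar m=\tilde m-\psi_{a_*}$, and apply Lemmas 5(c) and 6. This gives

$$
\mathcal B'=-\|\nabla\tilde\mu\|_2^2-\chi\int\nabla\tilde\mu\cdot\nabla\tilde n+2\int vY_{a_*}\cdot\nabla\tilde\mu+O(\mathcal R). \tag{20}
$$

*Step 3: the negative norm.* Test the equation for $g$ with $y=\mathcal Ng$. Integration by parts gives $\int(y-\Delta y)\operatorname{div}(By)=O(\|y\|_{H^1}^2)$. Hence

$$
\tfrac d{dt}\|g\|_*^2=O(\mathcal R). \tag{21}
$$

*Step 4: the nutrient.* For $w\in\mathcal H$ put $w_1=Y_b\cdot\nabla\mathcal Nw$. Interior regularity gives $\|w_1\|_{H^1}\le C\|w\|_2$ and $\|w_1\|_{H^2}\le C\|w\|_{H^1}$. By (12), $\psi_b\in H^1(0,T;L^2)$. The equation for $g$ gives

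$$
\Big|\int w\,\partial_t\psi_b\Big|=\Big|\langle\partial_tg,w_1\rangle+\int g\,\partial_tY_b\cdot\nabla\mathcal Nw\Big|\le C\mathcal D^{1/2}\|w\|_2+C\mathcal E^{1/2}\|w\|_{H^1}.
$$

Take $w=\tilde n$ here and in (16). With (17) we obtain

$$
\tfrac d{dt}\tfrac\kappa2\|\tilde n\|_2^2\le-D_0\|\nabla\tilde n\|_2^2+\kappa\eta\int\nabla\tilde\mu\cdot\nabla\tilde n+C\mathcal R. \tag{22}
$$

The left side is zero if $\kappa=0$.

*Step 5: combination.* Choose $K_2>0$ with $(K_2\kappa\eta-\chi)^2<4K_2D_0$. If $\kappa\eta\chi>0$, take $K_2=\chi/(\kappa\eta)$. Otherwise take $K_2$ large if $\kappa\eta=0$, and small if $\chi=0$. Set

$$\mathcal L=\mathcal B+K_1\big(\|g\|_*^2+\varepsilon^{1/2}\big)+\tfrac12K_2\kappa\|\tilde n\|_2^2.$$

For large $K_1$, this is comparable to $\mathcal E$ by (19), Lemma 5(d) and (12). In the corresponding combination of (20)–(22), the quadratic form in $(\nabla\tilde\mu,\nabla\tilde n)$ is negative definite. Young's inequality applied to $\mathcal R$ gives (18). ∎

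Cauchy–Schwarz bounds the last term of (18) only by $C\mathcal E^{1/4}\mathcal D^{1/2}$, which is too weak for Gronwall's lemma. The next two sections improve this bound after integration in time.

## 7. Test functions supported in one phase

Write $v=v_+-v_-$ and $d=d_+-d_-$ for the decompositions into positive and negative parts.

**Lemma 8.** *Let $\beta\in(0,1)$. If $\mathcal E$ is small in terms of $\beta$, there are $w^\pm\in H^1_0(\Omega)$ with $0\le w^\pm\le\theta|k|$ and*

$$
\|\nabla w^\pm\pm v_\pm\theta\nu\|_2^2\le\beta\mathcal D+C\mathcal E, \tag{23}
$$

$$
\int_{\{w^+>0\}}(1-u)+\int_{\{w^->0\}}u\le C\varepsilon^{1/8}. \tag{24}
$$

*The constant $C$ does not depend on $\beta$.*

*Proof.* If $\mathcal D>1$, take $w^\pm=0$; this works because $\|v\|_2^2\le C\mathcal E^{1/2}\le\beta$.

Assume now $\mathcal D\le1$. By Lemma 5(c) and (17),

$$|m|+|\nabla m|\le C+F,\qquad F\ge0,\qquad\|F\|_2^2\le C(\mathcal D+\mathcal E).$$

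In particular $\|m\|_{H^1}\le C$, so Lemma 3 applies with $f=m+\chi\eta\varphi$.

*Step 1: construction.* Let

$$\mathcal P(y)=\int F(x)|x-y|^{1-N}dx.$$

Its gradient is a multiple of the Riesz transform of $F1_\Omega$, so $\|\mathcal P\|_{H^1(\Omega)}\le C\|F\|_2$. For $K\ge1$ set $\omega=(1-\mathcal P/K)_+$. Then

$$\|1-\omega\|_{H^1}^2\le CK^{-2}(\mathcal D+\mathcal E).$$

Define

$$w^+=\omega\theta\,(k-3\rho-d_+)_+,\qquad w^-=\omega\theta\,(-k-3\rho-d_-)_+.$$

In the tube,

$$\nabla w^+=-\omega1_{\{0<d<k-3\rho\}}\nu+O\big(|k|+|\nabla_\Sigma k|+|\nabla_\Sigma\rho|+|\nabla\omega|\big).$$

By (10), $\|v_+-1_{\{0<d<k-3\rho\}}\|_2^2\le C\mathcal E$. This proves (23) for $w^+$ once $K=K(\beta)$ is large. The argument for $w^-$ is symmetric, here and below.

*Step 2: an exceptional set.* On $\{|d|<3r_0\}$ let

$$j_*=j+u(1-u)+\Xi_++|\varphi^2-1|+|\varphi-(2u-1)|\,(|m|+|\nabla m|),$$

and extend $j_*$ by zero. By Lemmas 3 and 4 and (6), $\|j_*\|_1\le C\varepsilon^{1/8}$. Let $\mathcal Z$ be the set where the Hardy–Littlewood maximal function of $j_*$ exceeds $\delta$. Then $|\mathcal Z|\le C\varepsilon^{1/8}$.

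We claim that $u(y)\ge1/2$ at every Lebesgue point $y\notin\mathcal Z$ of $u$ with $w^+(y)>0$. This implies (24), because then

$$\int_{\{w^+>0\}}(1-u)\le2\int u(1-u)+|\mathcal Z|.$$

Fix such a point $y=p+s\nu(p)$. Then $|s|<2r_0$, $s<k(p)-3\rho(p)$ and $\mathcal P(y)<K$.

Let $r_*\le r_0/2$ be a small number depending on $K$ and $\delta$, chosen below. For small $\mathcal E$ we have $\|\rho\|_\infty<r_*$. So we can pick $r\in(\rho(p),r_*)$ with $s<k(p)-3r$, and a point $p_0\in G\cap\Sigma_r(p)$.

Let $\Phi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put

$$\Phi_\ell(x)=\Phi(|x-y|/\ell),\qquad\Theta(\ell)=\ell^{1-N}\int\Phi_\ell\,e.$$

*Step 3: the energy is small at scale $r$.* Since $k$ is $1$-Lipschitz, $d<s+2r<k_0(p_0)$ on the ball $B_{2r}(y)$. This ball projects into $\Sigma'=\Sigma_{\hat Cr}(p_0)$. By (8), (9) and the definition of $G$,

$$
\int_{B_{2r}(y)}(1-u)\le\hat Cr\int_{\Sigma'}\Lambda+\int_{B_{2r}(y)}j+\hat C\int_{\Sigma'}|k_0-k_0(p_0)|\le\hat C\delta r^N. \tag{25}
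$$

Write $e=e_{\rm rel}+c_0\xi\cdot\nabla(1-u)$ and integrate by parts. Then

$$\Theta(r)\le\hat Cr^{1-N}\int_{\Sigma'}\Lambda+\hat Cr^{-N}\int_{B_{2r}(y)}(1-u)\le\hat C\delta.$$

*Step 4: the energy is small at all smaller scales.* We use the monotonicity computation of [14, 21]. For $Y=\Phi_\ell\,(x-y)$, the relations $\varepsilon|\nabla\varphi|^2=e+\Xi$ and $\Phi'\le0$ give

$$\int\mathbb T:\nabla Y\ge-\ell^N\Theta'(\ell)-\int\Phi_\ell\,\Xi.$$

By (13) and $y\notin\mathcal Z$, for $\ell\le r$,

$$\Theta'(\ell)\ge-\hat C\Big(\delta+\operatorname{avg}_{B_{2\ell}(y)}\big(|m|+\ell|\nabla m|\big)\Big).$$

The average is at most

$$C\int(|m|+|\nabla m|)\,|x-y|^{1-N}dx\le C(1+\mathcal P(y))\le CK.$$

For the term $\ell|\nabla m|$ this is immediate. For the term $|m|$, integrate $|\frac d{d\ell}\operatorname{avg}_{B_\ell}|m||\le\operatorname{avg}_{B_\ell}|\nabla m|$ up to radius $r_0$.

Choose $r_*$ with $CKr_*\le\delta$. Then $\Theta(\ell)\le\hat C\delta$ for all $0<\ell\le r$.

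*Step 5: the phase at $y$.* Let $u_\ell=\operatorname{avg}_{B_\ell(y)}u$. Poincaré's inequality and $c_0|\nabla u|\le e$ give

$$u_\ell(1-u_\ell)\le\operatorname{avg}_{B_\ell(y)}\big(u(1-u)+|u-u_\ell|\big)\le\delta+\hat C\Theta(\ell)\le\hat C\delta.$$

We now fix $\delta$, independently of $\beta$, so that $\hat C\delta<1/4$ for all the constants $\hat C$ above. Then $u_\ell\neq1/2$ for $0<\ell\le r$. By (25), $u_r\ge1-\hat C\delta>1/2$. By continuity, $u_\ell>1/2$ for all $\ell\le r$. Hence $u(y)\ge1/2$. ∎

## 8. The critical term

**Proposition 9.** *Let $a$ be smooth and $\beta\in(0,1)$. Suppose $\int_0^{t_1}\mathcal D\le1$, and suppose $\mathcal E$ is small in terms of $\beta$ on $[0,t_1]$. Then*

$$
\Big|\int_0^{t_1}\!\!\int vY_a\cdot\nabla\tilde\mu\Big|\le C\sqrt\beta\int_0^{t_1}\mathcal D+\frac C{\sqrt\beta}\Big(\int_0^{t_1}\mathcal E+\varepsilon^{1/40}\Big),
$$

*with $C$ independent of $\beta$ and $t_1$.*

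*Proof.* By linearity we may assume $a\ge0$. We treat $v_+$; for $v_-$, use $w^-$ and the phase $-1$. Put

$$A=v_+Y_a,\qquad\mathcal I(t)=\int A\cdot\nabla\tilde\mu,\qquad\tau=\varepsilon^{1/10},\qquad\alpha=\varepsilon^{1/40}.$$

*Step 1: continuity in time.* By (15), $\|\varphi(t')-\varphi(t)\|_*\le C|t'-t|^{1/2}$. Mollify at scale $r$ outside a boundary strip of width $r$. The bound $\|\nabla u\|_1\le C$ and (6) give

$$\|u(t')-u(t)\|_1\le C\big(r+r^{-1}|t'-t|^{1/2}+\varepsilon^{1/2}\big).$$

Take $r=\tau^{1/4}=\alpha$. For $|t'-t|\le\tau$ we obtain

$$
\|u(t')-u(t)\|_1+\|A(t')-A(t)\|_2^2\le C\alpha. \tag{26}
$$

*Step 2: a frozen test function.* Fix a time $t$ at which Lemma 8 applies, and let $w=a(t)w^+(t)\ge0$. Then

$$\nabla w=-A(t)+R,\qquad\|R\|_2^2\le C\,\Gamma(t),\qquad\Gamma:=\beta\mathcal D+\mathcal E+\alpha.$$

Let $t'\in[0,t_1]$ with $|t'-t|\le\tau$. By (24), (26) and (6),

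$$\int_{\{w>0\}}\big(|\varphi(t')-1|+|\varphi(t')-1|^2\big)\le C\alpha.$$

The function $\operatorname{div}(B(t')w)$ has integral zero, vanishes a.e. on $\{w=0\}$, and is bounded by $C(1+|R|)$. Therefore

$$\Big|\int\varphi(t')\operatorname{div}(B(t')w)\Big|=\Big|\int_{\{w>0\}}(\varphi(t')-1)\operatorname{div}(B(t')w)\Big|\le C\,\Gamma(t).$$

Since $w\le C\theta|k|$ at time $t$, Lemma 6 and (10) give $|\int S(t')w|\le C\mathcal E(t')^{1/2}\mathcal E(t)^{1/2}$. By (26),

$$\Big|-\int\nabla\tilde\mu(t')\cdot\nabla w-\mathcal I(t')\Big|\le C\,\Gamma(t)^{1/2}\mathcal D(t')^{1/2}.$$

Insert these three bounds into (15) and use Young's inequality. For a.e. such $t'$,

$$
\Big|\frac d{dt'}\int\varphi(t')w-\mathcal I(t')\Big|\le\Upsilon(t')+\Upsilon(t),\qquad\Upsilon:=C\sqrt\beta\,\mathcal D+\frac C{\sqrt\beta}(\mathcal E+\alpha). \tag{27}
$$

*Step 3: almost maximality.* For every $t'\in[0,t_1]$, (6) and (24) give

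$$
\int\big(\varphi(t')-\varphi(t)\big)w\le C\int(\varphi(t')-1)_++C\int_{\{w>0\}}|1-\varphi(t)|\le C\varepsilon^{1/8}.
$$

Use this at $t'=t\pm\tau$, together with (27) and $\varepsilon^{1/8}/\tau=\alpha$. For a.e. $t$ such that the relevant interval lies in $[0,t_1]$,

$$
\begin{aligned}
\frac1\tau\int_t^{t+\tau}\mathcal I&\le C\alpha+\Upsilon(t)+\frac1\tau\int_t^{t+\tau}\Upsilon,\\
-\frac1\tau\int_{t-\tau}^{t}\mathcal I&\le C\alpha+\Upsilon(t)+\frac1\tau\int_{t-\tau}^{t}\Upsilon.
\end{aligned}
$$

These inequalities no longer contain $w$, so its measurability in $t$ is not needed.

Since $|\mathcal I|\le C\mathcal D^{1/2}$, the integral of $|\mathcal I|$ over any interval of length at most $\tau$ is at most $C\tau^{1/2}\le C\alpha$. This settles the case $t_1\le\tau$.

If $t_1>\tau$, integrate the first inequality over $(0,t_1-\tau)$ and the second over $(\tau,t_1)$. By Fubini's theorem, the left sides equal $\pm\int_0^{t_1}\mathcal I+O(\alpha)$. Hence

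$$\Big|\int_0^{t_1}\mathcal I\Big|\le C\alpha+2\int_0^{t_1}\Upsilon,$$

which is the claim. ∎

### Proof of Theorem 1

Fix $\beta$ so small that the dissipation term in Proposition 9, with $a=a_*$, is absorbed by half of the term $c\mathcal D$ in (18). Then fix $\delta_1>0$ so that all the preceding results apply when $\mathcal E\le\delta_1$. Take $\delta_0<\delta_1$.

Let $T_*\le T$ be maximal such that $\mathcal E\le\delta_1$ on $[0,T_*]$ and $\int_0^{T_*}\mathcal D\le1$. By continuity, $T_*>0$. For $t\le T_*$, Propositions 7 and 9 give

$$\mathcal E(t)+\int_0^t\mathcal D\le C\big(\mathcal E(0)+\varepsilon^{1/40}\big)+C\int_0^t\mathcal E.$$

By Gronwall's lemma,

$$\sup_{[0,T_*]}\mathcal E+\int_0^{T_*}\mathcal D\le C\big(\mathcal E(0)+\varepsilon^{1/40}\big).$$

Since $\varepsilon^{1/2}\le\mathcal E(0)\le\delta_0$, the right side is less than $\min(\delta_1,1)$ for small $\delta_0$. Continuity then forces $T_*=T$.

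Estimate (4) follows from (3), (6), (17) and $\|\psi_a\|_{H^1}^2\le C\|g\|_2^2\le C\mathcal E^{1/2}$. ∎
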